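\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}
\numberwithin{equation}{section}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\A}{\mathbb A}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fh}{\mathfrak h}
\newcommand{\ft}{\mathfrak t}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fu}{\mathfrak u}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fm}{\mathfrak m}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
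\newcommand{\cQ}{\mathcal Q}
\newcommand{\cR}{\mathcal R}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\HH}{\mathrm H}
\newcommand{\bad}{\mathrm{bad}}
\newcommand{\nm}{|\cdot|}
\DeclareMathOperator{\eu}{eu}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\re}{Re}

\begin{document}

\title{Residual automorphic forms induced from Hecke characters}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Arthur's conjectures predict where Borel Eisenstein series can have square-integrable residues. For general Chevalley groups the complete answer was known for the trivial inducing character at level one. We treat all Hecke characters and arbitrary ramification at the finite places, over any global field. Residues occur exactly at the elliptic Arthur parameters, except that three families on $E_7$ and $E_8$ also require the nonvanishing of central values of quartic Hecke $L$-functions. We also compute the multiplicities of the Langlands quotients. Over number fields, the necessity of these conditions is proved for representations whose archimedean components are Langlands quotients, for instance spherical ones. Over function fields there is no restriction.

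\vspace{.2cm}
\noindent keywords: Arthur's conjectures, residual Eisenstein series, Hecke $L$-functions, central values, Springer fibers.
\end{abstract}

\section{Introduction}

The Eisenstein series on $SL(2)$ attached to a Hecke character $\eta$ has the ratio $L(s,\eta)/L(s+1,\eta)$ in its constant term. When $\eta$ is trivial, the pole of the numerator at $s=1$ produces a square-integrable residue. The zeros of the denominator produce poles as well, but these lie in the wrong half plane to enter the spectrum. In higher rank the two kinds of poles collide with each other, and with the poles of the local intertwining operators at ramified places. It is then difficult to decide which residues are square-integrable.

Arthur \cite{Arthur} conjectured that the discrete spectrum is indexed by elliptic parameters in the dual group. Miller \cite{Miller} completed the proof that each distinguished nilpotent orbit gives a square-integrable residue of the spherical series induced from the trivial character. In this paper we allow arbitrary characters and ramification, and prove a converse.

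Let $G$ be a Chevalley group (split and almost simple) over a global field $F$ with adeles $\A$. Let $B=NT$ be a Borel subgroup, $\Delta\supset\Delta^+$ the roots, and $W$ the Weyl group. We write $\fg$ for the Lie algebra of the \emph{dual} group $G^\vee$. Its Cartan subalgebra is $\ft=X^*(T)\otimes\C$, its root space for $\alpha^\vee$ is $\fg_\alpha$, and $(\cdot,\cdot)$ is its Killing form. A character of $T(F)\backslash T(\A)$ has the form $\xi=\chi\nm^\lambda$ with $\chi$ unitary and $\lambda\in\ft$ real. Put $\xi_\alpha=\xi\circ\alpha^\vee$ and
$$\fg^\chi=\ft\oplus\bigoplus_{\chi_\alpha=1}\fg_\alpha .$$
We call $\xi$ \emph{distinguished} if $2\lambda$ is the neutral element of an $\mathfrak{sl}_2$-triple in $\fg^\chi$ whose centralizer in $\fg^\chi$ is zero. This says that $\chi$ and the triple form an elliptic Arthur parameter.

Let $\cR(\xi)$ be the space of square-integrable automorphic forms concentrated along $B$ whose exponents lie in $W\xi$. These spaces make up the discrete spectrum attached to $B$, and we may assume $\lambda$ is dominant. Let $I(\xi)=\otimes_vI_v(\xi)$ be the normalized principal series, and let $J(\xi)=\otimes_vJ_v(\xi)$, where $J_v(\xi)$ is the sum of the Langlands quotients of $I_v(\xi)$. The stabilizer $W_\xi\subset W$ of $\xi$ acts on both by the normalized intertwining operators of section~\ref{sec:constant}.

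We call a distinguished $\xi$ \emph{obstructed} if $(G,\fg^\chi)$ appears in the table
\begin{center}
\begin{tabular}{|c||c|c|c|}
\hline
$G$ & $E_7$ & $E_8$ & $E_8$\\
\hline
$\fg^\chi$ & $2A_3+A_1$ & $A_7+A_1$ & $2A_3+2A_1$\\
\hline
\end{tabular}
\end{center}
and $L(\frac12,\chi_\alpha)=0$ for some root $\alpha$ such that $\chi_\alpha$ has order $4$.

\begin{thm}\label{main}
Let $G$ be a Chevalley group over a global field $F$, and let $\xi=\chi\nm^\lambda$ with $\lambda$ dominant.
\begin{itemize}
\item[(a)] Suppose $\xi$ is distinguished and not obstructed. Then $J(\xi)^{W_\xi}\neq0$, and residues of the Borel Eisenstein series at $\xi$ embed it into $\cR(\xi)$. Each irreducible constituent of $J(\xi)$ has the same multiplicity in $\cR(\xi)$ as in $J(\xi)^{W_\xi}$.
\item[(b)] Suppose $\cR(\xi)$ contains an irreducible $\pi$ such that $\pi_v$ occurs in $J_v(\xi)$ for each archimedean $v$; this holds if these $\pi_v$ are spherical. Then $\xi$ is distinguished and not obstructed. Moreover the Aubert dual of $\pi_v$ is tempered for each finite $v$.
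\end{itemize}
\end{thm}

\noindent For $\chi=1$ the representation in (a) is the spherical one of \cite{Miller}, where the groups $F_4$, $E_6$, $E_7$, and $E_8$ were treated by computer. The classical groups and $G_2$ had been studied earlier, in part with ramification, in \cite{Langlands,MWGL,Moeglin,KimG2,Kim}. Hundley and Miller \cite{HM} constructed residues for certain quadratic $\chi$ over $\Q$. De Martino, Heiermann, and Opdam \cite{DHO1} decomposed the span of normalized series for everywhere unramified $\chi$. No condition on central values is stated there; by (b), one is needed whenever such a $\xi$ is obstructed. The converse for $\chi=1$ at level one is due to these authors \cite{DHO1,DHO2} and to Kazhdan and Okounkov \cite{KO}, who describe an extension to other unramified data in \cite{KO2}. The unitarity of Arthur packets for real groups was recently proved by local methods \cite{AIMV}.

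Our method owes two ideas to \cite{KO}: to stratify by nilpotent orbits, and to regard the zeros of $L$-functions, paired by the functional equation, as Euler classes. The square-integrability argument in section~\ref{sec:generic} is the one Hegde \cite{Hegde} gave for $\chi=1$, applied to $\fg^\chi$. Ramification is handled by a description of Jacquet modules in the spirit of \cite{GKV}, and by a variant of the induction theorem of Kazhdan and Lusztig \cite{KL}.

We expect that the archimedean hypothesis in (b) is unnecessary, but we have not removed it. Nor do we compute the multiplicities of representations outside $J(\xi)$.

\begin{cor}
{\rm(i)} Over a function field, $\cR(\xi)\ne0$ if and only if $\xi$ is distinguished and not obstructed.

{\rm(ii)} There is a quadratic field $F$ and a distinguished $\xi$ for $E_7$ such that no constituent of $J(\xi)$ occurs in $\cR(\xi)$.
\end{cor}
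\begin{proof}
Part (i) is immediate. For (ii), take a quaternion extension of $\Q$ whose two-dimensional Artin representation has root number $-1$ \cite{Frohlich}. This representation is induced from a quartic character $\eta$ of a quadratic field $F$, so $L(\frac12,\eta)=0$. Let $\chi$ be the composition of $\eta$ with the fundamental weight $\omega_4$, which lies in the root lattice. Deleting the node $4$ from the affine diagram shows that $\fg^\chi=2A_3+A_1$. Its regular orbit gives an obstructed $\xi$.
\end{proof}

\section{Constant terms and the $L^2$ condition}\label{sec:constant}

From now on $\lambda$ is dominant. All $L$-functions are completed. Thus $\eta\mapsto L(0,\eta)$ has only simple poles, at $\eta=1$ and $\eta=\nm$, and its zeros satisfy $0<\re\eta<1$.

Let $M_v(w,\mu):I_v(\mu)\to I_v(w\mu)$ be the standard intertwining operator and $\Omega_{v,\mu}$ Jacquet's Whittaker functional, which is entire and nonzero. Put $\Lambda_v(\mu)=\prod_{\alpha>0}L_v(1,\mu_\alpha)$, and define $\Lambda(\mu)$ in the same way globally. Let $R_v(w,\mu)$ be the multiple of $M_v(w,\mu)$ satisfying
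\begin{equation}\label{whit}
\Lambda_v(w\mu)\,\Omega_{v,w\mu}\circ R_v(w,\mu)=\Lambda_v(\mu)\,\Omega_{v,\mu}.
\end{equation}
This normalization forces $R_v(w'w,\mu)=R_v(w',w\mu)R_v(w,\mu)$. By the computation of local coefficients \cite{Shahidi}, up to a nowhere vanishing entire factor
\begin{equation}\label{norm}
R_v(w,\mu)=M_v(w,\mu)\prod_{\alpha>0,\ w\alpha<0}\frac{L_v(1,\mu_\alpha)}{L_v(0,\mu_\alpha)} .
\end{equation}
We use the following standard facts.
\begin{itemize}
\item[(R1)] $R_v(w,\mu)\prod_{\alpha>0,\,w\alpha<0}L_v(1,\mu_\alpha)^{-1}$ is entire. In particular $R_v(w,\mu)$ is holomorphic at $\mu=\xi$.
\item[(R2)] $R_v(s_\alpha,\mu)=1$ if $\mu_{v,\alpha}=1$ and the operator is holomorphic at $\mu$. For simple $\alpha$ this follows from (\ref{whit}) and irreducibility in rank one; the general case follows by conjugation and continuity.
\item[(R3)] If $w_\ell$ is the long element, the image of $R_v(w_\ell,\xi)$ is the maximal semisimple quotient $J_v(\xi)$ of $I_v(\xi)$. No constituent of $J_v(\xi)$ occurs in the kernel. This is the Langlands classification \cite{BW}.
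\end{itemize}
With $R=\otimes_vR_v$, the global operator is $M(w,\mu)=\Lambda(w\mu)\Lambda(\mu)^{-1}R(w,\mu)$. The Eisenstein series has constant term
\begin{equation}\label{ct}
\int_{N(F)\backslash N(\A)}E(f,\mu,ng)\,dn=\sum_{w\in W}\frac{\Lambda(w\mu)}{\Lambda(\mu)}\,(R(w,\mu)f)(g).
\end{equation}
A form concentrated along $B$ is determined by this constant term, and a meromorphic family of such forms is holomorphic when its constant term is. Langlands' criterion says that the form is square-integrable if and only if its exponents $\mu$ satisfy $(\re\mu,\omega)<0$ for every nonzero dominant $\omega$. Finally, the forms in $\cR(\mu)$ are sums of Laurent coefficients of Eisenstein series at points of $W\mu$. See \cite[I.4.10--11, IV.1.9, V.3.13]{MW}.

\subsection{Lattices of test functions}

Let $\cO$ be the ring of holomorphic germs at $0\in\ft$, with maximal ideal $\fm$ and fraction field $\cK$. Put $\xi_y=\xi\nm^y$ and $y_\alpha=\langle y,\alpha^\vee\rangle$. Let $W_0\subset W_\xi$ be generated by the $s_\alpha$ with $\xi_\alpha=1$. A \emph{chamber} is a positive system $C=C_w=w^{-1}\Delta^+$, and $\fb_C\subset\fg$ is its Borel subalgebra. We call $C$ \emph{good} if $(\lambda,\omega)>0$ for every nonzero $C$-dominant $\omega$, and \emph{bad} otherwise.

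Let $\cL_C=\otimes_v\cL_{C,v}$, for $C=C_w$, be the $\cO$-module of meromorphic germs
$$y\mapsto R(w,\xi_y)^{-1}f(wy)\in I(\xi_y),$$
where $f(y)\in I((w\xi)\nm^y)$ is a holomorphic germ. By (R1) it contains $\cL=\cL_{\Delta^+}$. The group $W_\xi$ acts on germs by $(uf)(uy)=R(u,\xi_y)f(y)$, and $u\cL_C=\cL_{uC}$. By (R2), $W_0$ acts trivially on $\cL_v/\fm\cL_v$. Averaging therefore shows that
\begin{equation}\label{basis}
\text{each $\cL_v$ has an $\cO$-basis of $W_0$-invariant germs.}
\end{equation}
Write $\Tr_{W'}=\sum_{u\in W'}u$. For a finite set $S$ of finite places put $\cL_C^S=\bigotimes_{v\in S}\cL_{C,v}\otimes\bigotimes_{v\notin S}\cL_v$, and
$$\kappa_C(y)=\prod_{\alpha\in C}L(1,\xi_{y,\alpha}^{-1}),\qquad \cA^S=\sum_C\Tr_{W_\xi}(\kappa_C\cL_C^S).$$
Here and below, the subscript ``bad'' means that the sum is taken over bad $C$ only.

\begin{lem}\label{dual}
Let $\pi$ be irreducible, with $\pi_v$ occurring in $J_v(\xi)$ for all $v\notin S$. The multiplicity of its contragredient $\tilde\pi$ in $\cR(\xi^{-1})$ is at most $\dim\mathrm{Hom}_{G(\A)}(\cA^S/\cA^S_\bad,\pi)$.
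\end{lem}
\begin{proof}
Let $\phi\in\cR(\xi^{-1})$. The part of its constant term with exponent $(w\xi)^{-1}$ is a sum of terms $Df'(y)|_{y=0}$. Here $f'(y)\in I((w\xi)^{-1}\nm^{-y})$ is a holomorphic germ and $D$ is a differential operator with constant coefficients. For a germ $f(y)\in I((w\xi)\nm^y)$, let $[\phi,f]$ be the corresponding sum of the $D\langle f'(y),f(y)\rangle|_{y=0}$. This defines an invariant pairing of $\cR(\xi^{-1})$ with $\cL_{C_w}$. It depends on a finite jet of $f$, and it vanishes for bad $C_w$ by Langlands' criterion. If it vanishes for all $w$, then $\phi=0$.

We claim that $\sum_C[\phi,f_C]$ depends only on $\sum_C\Tr_{W_\xi}(\kappa_Cf_C)$. By the functional equation, $\phi$ is a sum of forms $DE(f'(y),\xi_y^{-1})|_{y=0}$, where we may arrange that every term of (\ref{ct}) is holomorphic. The adjoint of $M(w,\xi_y^{-1})$ is $M(w^{-1},w\xi_y)$. Hence such a form contributes
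$$D\Big\langle f'(y),\ \frac{\Lambda(\xi_y)}{\prod_{\alpha\in\Delta}L(1,\xi_{y,\alpha})}\sum_C\Tr_{W_\xi}(\kappa_Cf_C)\Big\rangle\Big|_{y=0},$$
which proves the claim.

A nonzero embedding of $\tilde\pi$ thus gives maps $\Psi_C:\cL_C\to\pi$, not all zero, which kill $\fm^k\cL_C$ for large $k$. Their restrictions to the $\cL_C^S$ define a map $\cA^S/\cA^S_\bad\to\pi$, and it remains to show that this map is nonzero. If it were zero, $\pi$ would be a subquotient of some $\cL_C/(\cL_C^S+\fm\cL_C)$. Then $\pi_v$ would occur in the cokernel of $R_v(w,\xi)$ for some $v\notin S$. Since $I_v(\xi)$ and $I_v(w\xi)$ have the same composition factors, $\pi_v$ would also occur in the kernel. That kernel lies in the kernel of $R_v(w_\ell,\xi)$, contradicting (R3).
\end{proof}

\subsection{Jacquet modules}

Let $v$ be finite. Put $\Delta_v^0=\{\alpha:\xi_{v,\alpha}=1\}$ and $\Delta_v^1=\{\alpha:\xi_{v,\alpha}=\nm_v\}$. Let $\Gamma_{C,v}$ be the module of $\cK$-valued functions $a$ on the set of chambers such that
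\begin{itemize}
\item[(i)] $a(D)\prod_{\alpha\in\Delta_v^1\cap D\setminus C}y_\alpha\in\cO$, and
\item[(ii)] $a(D)-a(s_\beta D)$ vanishes on $y_\beta=0$ for each $\beta\in\Delta_v^0$.
\end{itemize}
Put $\ell(D)=\#(C\setminus D)$. Call a family $(a_D)$ in $\Gamma_{C,v}$ \emph{triangular} if $a_D(D')=0$ whenever $D'\ne D$ and $\ell(D')\le\ell(D)$, and if
\begin{equation}\label{lead}
a_D(D)=\text{unit}\cdot\prod_{\beta\in\Delta_v^0\cap C\setminus D}y_\beta\ \prod_{\alpha\in\Delta_v^1\cap D\setminus C}y_\alpha^{-1}.
\end{equation}
A triangular family spans $\Gamma_{C,v}$. Indeed, let $D$ minimize $\ell$ on the support of $a$. For $\beta\in C\setminus D$ we have $\ell(s_\beta D)<\ell(D)$, so (i) and (ii) show that $a(D)\in\cO a_D(D)$. Subtract a multiple of $a_D$ and repeat.

\begin{lem}\label{jacquet}
The map $f\mapsto\hat f$, where $\hat f(C_w)=(R_v(w,\xi_y)f(y))(1)$, identifies the Jacquet module of $\cL_{C,v}$ with $\Gamma_{C,v}$. It commutes with the action of $W_0$ on germs and chambers.
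\end{lem}
\begin{proof}
The Jacquet module of $\cL_v\otimes\cK$ has dimension $|W|$, and our $|W|$ functionals transform by distinct characters of $T(F_v)$. Exactness of the Jacquet functor gives injectivity. Equivariance follows from the cocycle relation, (i) from (R1), and (ii) from (R2).

Now write $C=C_w$ and $D=C_{uw}$. Take a section of $I_v((w\xi)\nm^y)$ supported in a small neighborhood of $Bu^{-1}$ that meets only $Bu^{-1}B$ and cells of larger dimension. The integrals $(M_v(u')f)(1)$ vanish for $u'\neq u$ of length at most that of $u$. For $u'=u$ we can make the integral a unit. By (\ref{norm}), these sections give a triangular family.
\end{proof}

Put $\Gamma_C=\bigotimes_{v\in S}\Gamma_{C,v}$, which is $\cO$ if $S$ is empty, and
$$\cJ=\sum_C\Tr_{W_0}(\kappa_C\Gamma_C).$$
The module $\cA^S$ is a quotient of $\sum_C\Tr_{W_0}(\kappa_C\cL_C^S)$. By (\ref{basis}), the Jacquet module at $S$ of the latter is a direct sum of copies of $\cJ$. Every constituent of a principal series has nonzero Jacquet module. So in the setting of Lemma~\ref{dual}:
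\begin{equation}\label{reduction}
\text{if $\tilde\pi\subset\cR(\xi^{-1})$, the Jacquet module of $\otimes_{v\in S}\pi_v$ is a nonzero quotient of $\cJ/\cJ_\bad$.}
\end{equation}

\section{Geometric method}\label{sec:method}

For a Hecke character $\eta$, let $\fg[\eta]$ be the sum of the $\fg_\alpha$ with $\xi_\alpha=\eta$, together with $\ft$ if $\eta=1$. Let $H\subset G^\vee$ be the connected group with Lie algebra $\fh=\fg[1]$; its Weyl group is $W_0$. It acts on $V=\fg[\nm]$ with finitely many orbits \cite{Vinberg}. Define $H_v\supset H$ and $V_v\supset V$ in the same way from $\xi_v$. Let $\cB_v$ be the union of the orbits $H_v\fb_C$ in the flag variety of $\fg$, and put $\cB=\prod_{v\in S}\cB_v$.

The zeros of $L(0,\cdot)$ are symmetric under $\eta\mapsto\eta'=\nm\eta^{-1}$. A zero with $\eta=\eta'$ has even order, because characters of order at most two have root number $1$. So there is a list $\eta_1,\eta_1',\dots,\eta_m,\eta_m'$ of zeros in which each $\xi_\alpha$ appears as often as $L(0,\cdot)$ vanishes there. Put
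$$\Xi=\bigoplus_i\fg[\eta_i^{-1}],\qquad\Xi'=\bigoplus_i\fg[\eta_i'].$$
Then $[V,\Xi]\subset\Xi'$, and the eigenvalues of $\lambda$ on $\Xi$ lie in $(-1,0)$. Write $\eu$ for the equivariant Euler class, which for a representation is the product of its weights. The functional equation gives
\begin{equation}\label{kappa}
\eu(V)\,\kappa_C=\text{unit}\cdot\frac{\eu(V/V\cap\fb_C)\,\eu(\Xi/\Xi\cap\fb_C)\,\eu(\Xi'\cap\fb_C)}{\eu(\fh/\fh\cap\fb_C)} .
\end{equation}

\subsection{Cohomology classes}

For a smooth $H$-variety $Y$ with an equivariant map $\mathbf e:Y\to V$, put
$$\Sigma(Y)=\{(p,x,(\fb_v))\in Y\times\Xi\times\cB:\ [\mathbf e(p),x]=0,\ \mathbf e(p)\in\fb_v\text{ for all }v\in S\}.$$
Let $\cH(Y)=\HH^*_{H,\Sigma(Y)}(Y\times\Xi\times\cB)$ be equivariant cohomology with supports in $\Sigma(Y)$ and complex coefficients. It equals the equivariant Borel--Moore homology of $\Sigma(Y)$. We use pullback, proper pushforward, the exact sequence of an open subset, and the localization formula \cite{AF,CG}.

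Let $Y_C=\{(e,\fb):\fb\in H\fb_C,\ e\in V\cap\fb\}$, with its proper map $\pi_C:Y_C\to V$. We form three kinds of classes over $Y_C$. The first are the polynomials $g\in\C[\ft]=\HH_H^*(Y_C)$. The second is a class $z_C$ on $Y_C\times\Xi$ supported on $\{[e,x]=0\}$. It is the Thom class of the subbundle $\Xi\cap\fb$ times the localized Euler class of the section $[e,x]$ of $\Xi'\cap\fb$ on that subbundle. The third come by restriction from
$$\cG_{C,v}=\HH^*_{T^\vee,Z_{C,v}}\big((V_v\cap\fb_C)\times\cB_v\big),\qquad Z_{C,v}=\{(e,\fb):e\in\fb\}.$$
For $f_v\in\cG_{C,v}$ put
$$c_C(g,f)=\pi_{C*}\Big(g\,z_C\prod_{v\in S}f_v\Big)\in\cH(V),$$
and let $\cZ$ be the span of these classes.

For $f\in\cG_{C,v}$ put $\hat f(D)=f|_{(0,\fb_{-D})}\prod_{\alpha\in\Delta_v^1\cap D}y_\alpha^{-1}$. This function satisfies (i) by the support condition. It satisfies (ii) because $\fb_{-D}$ and $\fb_{-s_\beta D}$ lie on a curve of weight $\beta^\vee$. Over the Bruhat cell of $\cB_v$ through $\fb_{-D}$, taken relative to $C$, the variety $Z_{C,v}$ is a vector bundle. Its normal weights at $(0,\fb_{-D})$ are indexed by $\Delta_v^1\cap C\cap D$ and $\Delta^0_v\cap D\setminus C$. So the closures of these bundles give a triangular family, and $\cG_{C,v}$ spans $\Gamma_{C,v}$.

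Restrict $c_C(g,f)$ to the fixed points $(0,0,(\fb_{-D_v}))$ and divide by $\eu(V)\prod_v\prod_{\alpha\in\Delta_v^1\cap D_v}y_\alpha$. By the localization formula and (\ref{kappa}), the result is $\Tr_{W_0}(\text{unit}\cdot\kappa_C\,g\otimes_v\hat f_v)$, with the unit depending only on $C$. Since $\cO=\C[\ft]\,\cO^{W_0}$, we obtain a surjection
\begin{equation}\label{surj}
(\cZ/\cZ_\bad)\otimes_{\C[\ft]^{W_0}}\cO^{W_0}\longrightarrow\cJ/\cJ_\bad .
\end{equation}

\begin{lem}\label{sl2}
Let $(e,h,e^-)$ be an $\mathfrak{sl}_2$-triple in $\fg$. Let $\omega$ be a semisimple element with real eigenvalues that commutes with $h$, and suppose $e\in\fg_{\omega\ge0}$. Then $(h,\omega)\ge0$. If equality holds, the triple lies in $\fg_{\omega\ge0}$.
\end{lem}
\begin{proof}
We have $(h,\omega)=\int_\R\mathrm{tr}(h\,|\,\fg_{\omega\ge t})\,dt$. Each $\fg_{\omega\ge t}$ is stable under $e$ and $h$, and on it $e^k$ maps the $h$-weight $-k$ injectively to the weight $k$. So each trace is nonnegative, and it is zero only for an $\mathfrak{sl}_2$-submodule. In the case of equality $e^-$ therefore normalizes $\fg_{\omega\geq0}$, and so lies in it.
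\end{proof}

If $\xi$ is distinguished, the element $e$ of its triple lies in $V$. Its orbit is open, because $[\fh,e]=V$, and its stabilizer is finite. Furthermore
\begin{equation}\label{good}
e\in\pi_C(Y_C)\quad\Longrightarrow\quad C\text{ is good}.
\end{equation}
To see this, apply Lemma~\ref{sl2} to an $H$-conjugate of a nonzero $C$-dominant $\omega$, noting that $H$ fixes $\lambda=h/2$. Equality would put the triple and the image of the dual homomorphism $\hat\chi$ in a proper parabolic subgroup, hence in a Levi factor of it. The center of that factor would contradict the definition of a distinguished character.

\subsection{Removing one orbit at a time}

\begin{prop}\label{key}
If $\xi$ is not distinguished, then $\cZ=\cZ_\bad$. If $\xi$ is distinguished, every element of $\cZ$ that vanishes over the open orbit of $V$ lies in $\cZ_\bad$.
\end{prop}
\begin{proof}
Number the orbits $O_1,O_2,\dots$ in $V$ so that each $U_j=O_1\cup\dots\cup O_j$ is open. Fix $j$. Choose $e\in O_j$ whose stabilizer $Z\subset H$ has a maximal torus $A\subset T^\vee$, and let $\fa$ be the Lie algebra of $A$. Complete $e$ to a triple in $\fg^\chi$ that commutes with $A$ and has $h\in\fh$. Then $\nu=\lambda-h/2$ centralizes $e$ and $A$, so $\nu\in\fa$. If $A=1$, then $\lambda=h/2$, the character $\xi$ is distinguished, and $j=1$. It therefore suffices to prove the following when $A\ne1$:
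\begin{quote}
if $c\in\cZ$ vanishes over $U_{j-1}$, then some element of $\cZ_\bad$ agrees with $c$ over $U_j$.
\end{quote}

Choose a cocharacter $\omega$ of $A$ with $\fg^\omega=\fg^A$, such that every root negative on $\nu$ is positive on $\omega$. Put $\fp=\fg_{\omega\ge0}=\fg^A\oplus\fu$, so that $\nu\le0$ on $\fp$. Let $P\subset H$ and $P_v\subset H_v$ be the parabolic subgroups cut out by $\fp$. The kernel of $\ad e$ has $h$-weights $\geq0$, and its cokernel has $h$-weights $\le0$. Hence for $\ad e:\fg[\eta]\to\fg[\eta\nm]$ we have $\nu\le\re\eta$ on the kernel and $\nu\ge\re\eta+1$ on the cokernel. The same holds locally. As $\ad e$ commutes with $A$, we get (1)--(3) below.
\begin{itemize}
\item[(1)] The orbits $Pe\subset V\cap\fp$, $P_ve\subset V_v\cap\fp$, and $H^Ae\subset V^A$ are open.
\item[(2)] With $\Xi^e$ the kernel of $\ad e$, the sequence $0\to\Xi^e\to\Xi\cap\fu\to\Xi'\cap\fu\to0$ is exact.
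\item[(3)] The normal space $V/[\fh,e]$ has no zero weight for $A$.
\item[(4)] Every $C$ with $\fb_C\subset\fp$ is bad.
\end{itemize}
Statement (4) holds because $(h,\omega)=([e,e^-],\omega)=0$, so that $(\lambda,\omega)=(\nu,\omega)\le0$.

\medskip\noindent\emph{Step 1: $O_j\cap\fp=Pe$.}
We must show that the projective variety $X=\{\fp'\in H\fp:e\in\fp'\}$ equals $Z\fp$. By (1), $Z\fp$ is open in $X$. By Borel's fixed point theorem it is enough to show that each $A$-fixed $\fp'\in X$ lies in $Z\fp$.

Write $\fp'=\gamma\fp$, with $\gamma\in H$ chosen so that $\omega'=\gamma\omega$ commutes with $A$. Then $\omega'$ commutes with $\lambda$, $\nu$, and $h$, and $(\lambda,\omega')=(\lambda,\omega)$. Since $-\nu$ and $\omega$ lie in a common closed Weyl chamber, $(\nu,\omega')\ge(\nu,\omega)$. Thus $(h,\omega')\le(h,\omega)=0$, and the triple lies in $\fp'$ by Lemma~\ref{sl2}.

The triple, $A$, and the image of $\hat\chi$ generate a reductive group, which lies in a Levi factor. So there is a unipotent $n$ in the radical of the parabolic subgroup of $\fp'$ such that $n\omega'$ commutes with this group. As $n$ is determined by $n\omega'$, it commutes with $\hat\chi$ and $\lambda$, so $n\in H$. Replacing $\gamma$ by $n\gamma$, we get $\omega'\in\fa$. Then $\fg^A\subset\fg^{\omega'}=\gamma\fg^A$, so $\gamma$ normalizes $\fg^A$. It therefore preserves the open orbit $H^Ae$, which gives $\gamma\in ZH^A$ and $\fp'\in Z\fp$.

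\medskip\noindent\emph{Step 2: a divisibility statement.}
Let $\Sigma_e=\Xi^e\times\cB_e$ be the fiber of $\Sigma(V)$ over $e$, and put $\cM=\HH^*_{A,\Sigma_e}(\Xi\times\cB)$. When $\fb_C\subset\fp$, the map $\pi_C$ factors through $Y_P=H\times_P(V\cap\fp)$. Let $\Theta_C(g,f)\in\cH(Y_P)$ be the pushforward of $g\,z_C\prod f_v$. The restrictions of these classes to the point $(1,e)$ span a $\C[\fa]$-submodule $\cN\subset\cM$. We claim:
\begin{equation}\label{sat}
\text{if $m\in\cM$ and $qm=c|_e$ with $c\in\cZ$ and $0\ne q\in\C[\fa]$, then $m\in\cN$.}
\end{equation}

Let $\cQ=\prod\cQ_v$ run over the orbits of $\prod P_v$ on $\cB$, in a total order refining the closure order. The cocharacter $\omega$ contracts $\cQ$ onto a component $\cQ^A$ of $\cB^A$. Restriction to $\Xi^A\times\cQ^A$ gives a map
$$\rho_\cQ:\cM\longrightarrow E_\cQ\otimes\C[\fa],\qquad E_\cQ=\HH^*_{\{0\}\times(\cB_e\cap\cQ^A)}(\Xi^A\times\cQ^A).$$
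Repeat the construction of the classes $c_C(g,f)$ with $H$, $V$, $\Xi$, $\Xi'$, $V_v$, and $\cB_v$ replaced by their $A$-fixed parts, and restrict the results to $e$. Call these the \emph{fixed classes}. Since $A$ acts trivially throughout, they span $\bigoplus_\cQ U_\cQ\otimes\C[\fa]$ for certain subspaces $U_\cQ\subset E_\cQ$.

The components of $Y_C^A$ are the fixed versions of the $Y_{uC}$, for $u\in W_0$. On them $z_C$ restricts to the fixed version of $z_{uC}$ times an Euler class, and $f_v$ restricts to an element of the fixed version of $\cG_{uC,v}$. So the localization formula for $A$ gives
\begin{equation}\label{generic}
\rho_\cQ(c|_e)\in U_\cQ\otimes\C(\fa)\qquad\text{for all }c\in\cZ.
\end{equation}

Now consider the vector bundle $\mathcal E_v=\{(e',\fb)\in(V_v\cap\fp)\times\cQ_v:e'\in\fb\}$ over $\cQ_v$. By (1), its equivariant projection to $V_v\cap\fp$ is a submersion over $e$, as in \cite{DLP}. Hence $\Sigma_e\cap(\Xi\times\cQ)$ is smooth, and it contracts onto its $A$-fixed locus. Let $\varepsilon_\cQ$ be the Euler class of the moving part of its normal bundle along that locus. By (2),
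$$\varepsilon_\cQ=\eu(\Xi/\Xi\cap\fp)\,\eu(\Xi'\cap\fu)\prod_v\varepsilon_v,$$
where $\varepsilon_v$ is the Euler class of the moving part of the normal bundle of $\mathcal E_v$ in $(V_v\cap\fp)\times\cB_v$. Each $\varepsilon_v$ is an $H_v^A$-equivariant class on $\cQ_v^A$, and so can be absorbed into $f_v$. Thus $\varepsilon_\cQ$ preserves $U_\cQ\otimes\C[\fa]$, and it is invertible over $\C(\fa)$.

Let $\cM_{\le\cQ}\subset\cM$ consist of the classes coming from the part of $\Sigma_e$ over orbits $\le\cQ$. If $m\in\cM_{\le\cQ}$, the Thom isomorphism gives $\rho_\cQ(m)=\varepsilon_\cQ m'$. Here $m'\in E_\cQ\otimes\C[\fa]$ is the restriction to the smooth piece over $\cQ$ of a class representing $m$. If $m'=0$, then $m\in\cM_{<\cQ}$.

Conversely, we show that each element of $\varepsilon_\cQ(U_\cQ\otimes\C[\fa])$ is $\rho_\cQ$ of an element of $\cN\cap\cM_{\le\cQ}$. A chamber of $\fg^A$ extends to a unique $C$ with $\fb_C\subset\fp$. The part of $Z_{C,v}$ over $\cQ_v$ is the preimage of its fixed version under the affine bundle $\mathcal E_v\to\mathcal E_v^A$. The homology of the fixed version is spanned by closures of cells. Pulling back such a cycle and taking the closure gives $f_v\in\cG_{C,v}$, supported over $\overline{\cQ_v}$. Its restriction to the fixed locus over $\cQ_v^A$ is $\varepsilon_v$ times the original cycle. Likewise $z_C$ restricts to its fixed version times $\eu(\Xi/\Xi\cap\fp)\eu(\Xi'\cap\fu)$. The fiber bundle $Y_C\to H/P$ shows that the preimage of $V^A\subset Y_P$ is the fixed version of $Y_C$, and that this base change is transversal. So $\rho_\cQ(\Theta_C(g,f)|_{(1,e)})$ is $\varepsilon_\cQ$ times the corresponding fixed class, as required.

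We can now prove (\ref{sat}). Formula (\ref{generic}) applies also to elements of $\cN$, by the same localization for $Y_C\to Y_P$. Suppose $m\in\cM_{\le\cQ}$ has all its restrictions in $\bigoplus_{\cQ'}U_{\cQ'}\otimes\C(\fa)$. Then
$$m'\in(U_\cQ\otimes\C(\fa))\cap(E_\cQ\otimes\C[\fa])=U_\cQ\otimes\C[\fa].$$
Subtracting an element of $\cN$ moves $m$ into $\cM_{<\cQ}$. Descending induction on $\cQ$ proves (\ref{sat}).

\medskip\noindent\emph{Step 3: conclusion.}
Over $U_j$ we have $c=\iota_*c_0$, where $c_0\in\cH(O_j)$ and $\iota$ is the inclusion of $O_j$. Then $c|_e=\eu(V/[\fh,e])\,c_0|_e$. By (3) and (\ref{sat}), some linear combination $\Theta$ of the $\Theta_C(g,f)$ restricts to $c_0|_e$ at $(1,e)$.

By (1), the image of $Y_P$ in $V$ is $\overline{O_j}$. By Step 1, the part of $Y_P$ over $U_j$ is $H/(Z\cap P)$. Since $A$ is a maximal torus of $Z\cap P$, the restriction $\cH(H/(Z\cap P))\to\cM$ is injective. So over $U_j$ the class $\Theta$ is the pullback of $c_0$.

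Multiply $\Theta$ by the $d$-th power of the Chern class of an ample equivariant line bundle on $H/P$, where $d=\dim Z/(Z\cap P)$. Now push forward to $V$. The result lies in $\cZ_\bad$ by (4). Over $U_j$ it is a positive multiple of $\iota_*c_0$, since the fiber $Z/(Z\cap P)$ is projective.
\end{proof}

\section{Results for distinguished characters}\label{sec:results}

Let $\xi$ be distinguished, with triple $(e,h,e^-)$ and open orbit $O_1=He$. Then $\lambda=h/2$ has half-integral eigenvalues. So $\Xi$ and $\Xi'$ lie in the eigenspaces for $-\frac12$ and $\frac12$, and $\ad e:\Xi\to\Xi'$ is bijective. In particular $\Xi=0$ unless a central value $L(\frac12,\chi_\alpha)$ vanishes at a root with $\langle\lambda,\alpha^\vee\rangle=\frac12$.

\begin{lem}\label{parity}
The eigenvalues of $\lambda$ on $\fg$ are integers except in the cases below. In those cases $e$ is regular in $\fg^\chi$. The nonintegral eigenvalues occur exactly on the listed $\fg^\chi$-modules $U$ and their duals, and these are the eigenspaces on which $\chi$ has order $4$.
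\begin{center}
\begin{tabular}{|c|c|c|}
\hline
$G$ & $\fg^\chi$ & $U$\\
\hline
$E_7$ & $2A_3+A_1$ & $4\otimes4\otimes2$\\
$E_8$ & $A_7+A_1$ & $(\wedge^28)\otimes2$\\
$E_8$ & $2A_3+2A_1$ & $4\otimes4\otimes2\otimes1,\quad4\otimes4^*\otimes1\otimes2$\\
$E_8$ & $D_5+A_3$ & $16\otimes4$\\
\hline
\end{tabular}
\end{center}
\end{lem}
\begin{proof}
The subalgebra $\fg^\chi$ is semisimple of maximal rank, and $e$ is distinguished in it, hence even \cite{CM}. So we may assume that its root lattice has even index in that of $\fg$. If $\fg$ is classical, the Jordan blocks of $e$ all have the same parity, and $\lambda$ is integral on $\fg$.

For exceptional $\fg$ we go through the list of Borel and de Siebenthal \cite{BdS}. In an orthogonal algebra with odd Jordan blocks $d_i$, the coordinates of $\lambda$ have sum $\sigma=\sum(d_i^2-1)/8$. The eigenvalues on the spin modules lie in $\sigma/2+\mathbb Z$. For distinguished elements $\sigma$ is $1$ in $\mathfrak{so}_4$, $3$ in $\mathfrak{so}_6$, and $6$ or $4$ in $\mathfrak{so}_8$. In $\mathfrak{so}_{10}$ it is $10$ (regular) or $7$. It is odd in $\mathfrak{so}_{12}$ and even in $\mathfrak{so}_{16}$.

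For $2A_1\subset G_2$, $C_3+A_1\subset F_4$, and $A_5+A_1\subset E_6$, the complements are $4\otimes2$, $14\otimes2$, and $20\otimes2$. Both factors have nonintegral eigenvalues, so the products have integral ones. The other subalgebras of $F_4$ lie in $B_4$. There $e$ has Jordan type $(9)$, $(7,1,1)$, $(5,3,1)$, or $(3,3,1,1,1)$, and $\sigma$ is even.

In $E_7$, the complement $\wedge^48$ of $A_7$ is integral. The other subalgebras have the form $\mathfrak k+A_1\subset D_6+A_1$, and the latter has complement $32\otimes2$. Here $\sigma$ is odd for $\mathfrak k=D_6$, $D_4+2A_1$, and $6A_1$. It is even for $\mathfrak k=2A_3$.

In $E_8$, the subalgebras of $D_8$ are $D_8$, $D_6+2A_1$, $2D_4$, $D_4+4A_1$, $8A_1$, $2A_3+2A_1$, and $D_5+A_3$. The complement of $D_8$ is a half-spin module, and $\sigma$ is odd only for the regular orbits of the last two. The remaining subalgebras are $\mathfrak k+A_1\subset E_7+A_1$, and the latter has complement $56\otimes2$. The eigenvalues on $56$ are nonintegral for $\mathfrak k=E_7$ and $A_5+A_2$. They are integral for $\mathfrak k=A_7$, where $56=\wedge^28\oplus\wedge^68$.

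In the four cases found, the quotient of root lattices is $\mathbb Z/4$ or $\mathbb Z/4\times\mathbb Z/2$. Each nonzero class contains a root, so $\chi$ is injective on the quotient. The classes of order $4$ are the listed modules and their duals.
\end{proof}

For $f\in\cL^{W_0}$ put
$$E^*(f,y)=\eu(V)\,\Lambda(\xi_y)\,E(f(y),\xi_y),\qquad F_{C_w}(y)=R(w,\xi_y)f(y).$$
The $F_C$ are holomorphic, and $F_{uC}(uy)=F_C(y)$ for $u\in W_0$. Since $\Lambda(w\xi_y)=\kappa_{-C_w}$, the constant term of $E^*(f,y)$ is
\begin{equation}\label{ctstar}
\sum_{C\bmod W_0}\eu(V)\,\Tr_{W_0}(\kappa_CF_{-C}).
\end{equation}
By (\ref{kappa}), each summand is a pushforward along $\pi_C$ (take $S=\emptyset$), with coefficients in $\cO^{W_0}$. Hence $E^*(f,y)$ is holomorphic at $y=0$. The summand for $C=-C_w$ has exponent $w\xi$, which satisfies Langlands' criterion exactly when $C$ is good.

\subsection{The case $\Xi=0$}\label{sec:generic}

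Take $S=\emptyset$, so that $\cH(V)=\HH^*_H(V)$. The value of a class at $y=0$ is its component in degree zero, which can be computed at the point $e$. By (\ref{good}) the bad summands of (\ref{ctstar}) vanish at $y=0$. So $E^*(f,0)$ is square-integrable. By (\ref{basis}) it depends only on $f(0)$.

Let $f$ be $W_\xi$-invariant. The terms with exponent $w_\ell\xi$ then add up to $|W_\xi/W_0|$ times the summand for $C=\Delta^+$. As $V\subset\fb_{\Delta^+}$, that summand is the divided difference operator of the long element of $W_0$, applied to a unit times $F_{-\Delta^+}$. Evaluate it at $y=0$ and at $tk$, with $t\in T(\A)$ and $k$ in the maximal compact subgroup. The result is a character of $t$ times a polynomial in $\log|t|$. Its part of degree $\dim(\fh/\fh\cap\fb_{\Delta^+})$ is a fixed nonzero polynomial times $(R(w_\ell,\xi)f(0))(k)$. Thus
\begin{equation}\label{nonzero}
\text{the residue is nonzero whenever $f(0)$ has nonzero image in $J(\xi)$.}
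\end{equation}

\subsection{The obstructed cases}\label{sec:obstructed}

Suppose $\xi$ is obstructed, so that $\Xi\ne0$ and $H=T^\vee$. We show that every $c_C(g,f)$ vanishes over $O_1$, for any $S$. This is clear unless $V\subset\fb_C$. In that case $z_C|_e$ lies in $\HH^{2(\dim\Xi+d)}_{\{0\}}(\Xi)$, where
$$d=\dim(\Xi'\cap\fb_C)-\dim(\Xi\cap\fb_C).$$
This group is zero if $d>0$, and the stabilizer of $e$ is finite. So it suffices to show that $\fb_C$ meets the $\frac12$-eigenspace of $\lambda$ on $U$ in larger dimension than the $(-\frac12)$-eigenspace. Here $U$ is any module in the first three rows of Lemma~\ref{parity}, or its dual.

Write $U=U'\otimes\C^2$, with weights $\gamma\pm\delta$, where $U'$ is $4\otimes4$ or $\wedge^28$ up to duals. The weights $\gamma$ of $U'$ at levels $\gamma(\lambda)=-1,0,1$ number $3,4,3$. The four of level $0$ have sum zero. Join two weights when they differ by a simple root of $\fg^\chi$. Then levels $0$ and $1$ form a path on seven vertices, and so do levels $0$ and $-1$.

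Let $\omega$ be strictly $C$-dominant. Let $a_k^\pm$ count the $\gamma$ of level $k$ with $(\gamma\pm\delta)(\omega)>0$. These conditions persist when a simple root of $\fg^\chi$ is added to $\gamma$. Since $\delta(\omega)>0$ and the weights of level $0$ sum to zero, we have $a_0^+>0$ and $a_0^-<4$. In a path on seven vertices, a nonempty set of $k$ of the three even-numbered vertices has more than $k$ neighbors. A proper subset of $k$ of the four odd-numbered vertices has at least $k$ neighbors. Hence $a_0^+>a_{-1}^+$ and $a_1^-\ge a_0^-$. The two dimensions in question are $a_0^++a_1^-$ and $a_{-1}^++a_0^-$, so $d>0$.

Proposition~\ref{key} now gives $\cZ=\cZ_\bad$ for obstructed $\xi$.

\subsection{The case $D_5+A_3$}\label{sec:D5}

Here $e$ is regular, and the residue survives even when $\Xi\ne0$. We have $H=T^\vee$. Also $W_\xi=1$: an element of $W_\xi$ induces a diagram automorphism of $\fg^\chi$ preserving the module $16\otimes4$, and only the identity does so.

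Let $\omega\in\ft$ vanish on the simple roots of $D_5+A_2$ and be positive on the remaining simple root of $A_3$. It has no zero eigenvalue on $U$ or $U^*$. Let $(e_1,h_1,e_1^-)$ be the regular triple in $D_5+A_2$. Under it $16$ splits into irreducibles of dimensions $11$ and $5$, and $4=1\oplus3$. The condition $\lambda=-\frac12$ means $h_1=-4$ on $16\otimes1$ and $h_1=2$ on its dual. It means $h_1=0$ on $16\otimes3$ and $h_1=-2$ on its dual. Now $16$ has no summand of dimension $3$, and $16\otimes3$ has none of dimension $1$. Hence $\ad e_1:\Xi\to\Xi'$ is injective, and so bijective.

Restrict (\ref{kappa}) to the line $y=t\omega$. It vanishes identically unless $e_1\in\fb_C$. If $e_1\in\fb_C$, its order at $t=0$ is
$$\dim\Xi+d+\dim(V/V\cap\fb_C),$$
with $d$ as in section~\ref{sec:obstructed}. By the injectivity of $\ad e_1$ we have $d\ge0$. The order is therefore at least $\dim\Xi$, and equality forces $e\in\fb_C$, so that $C$ is good by (\ref{good}). Equality does hold for the chamber consisting of the roots positive on $\omega$ and the positive roots of $D_5+A_2$, since $\ad e_1$ is bijective and commutes with $\omega$.

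It follows that $\lim_{t\to0}t^{-\dim\Xi}E^*(f,t\omega)$ exists, is square-integrable, and depends only on $f(0)$. One term of its constant term is a nonzero multiple of some $R(w,\xi)f(0)$. Since $R(w_\ell,\xi)$ factors through $R(w,\xi)$, statement (\ref{nonzero}) holds here too.

\subsection{Proof of Theorem~\ref{main}}

(a) By Lemma~\ref{parity}, either $\Xi=0$ or we are in the case of section~\ref{sec:D5}. Each vector of $I(\xi)^{W_\xi}$ extends to an invariant germ, by averaging. So in both cases the residue defines a $G(\A)$-map $I(\xi)^{W_\xi}\to\cR(\xi)$. Its image is semisimple, so it factors through $J(\xi)^{W_\xi}$. There it is injective by (\ref{nonzero}).

By (\ref{whit}), $\Omega_{v,\xi}$ is a nonzero $W_\xi$-invariant functional. Hence $I_v(\xi)^{W_\xi}$ is a nonzero direct summand of $I_v(\xi)$, and $J_v(\xi)^{W_\xi}\ne0$. For almost all $v$ this space contains the spherical vector. Thus $J(\xi)^{W_\xi}\neq0$.

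For the upper bound on multiplicities take $S=\emptyset$. The space $\cH(O_1)$ has dimension at most one, since $\Xi^e=0$ and the stabilizer of $e$ is finite. By Proposition~\ref{key} and (\ref{surj}), so does $\cJ/\cJ_\bad$. If $\Xi=0$, then $\cJ=\eu(V)^{-1}\cO^{W_0}$; the chamber $\Delta^+$ alone gives all of this module. By (\ref{basis}), $\cA^\emptyset$ then equals $\eu(V)^{-1}\cL^{W_\xi}$, and $\cA^\emptyset_\bad$ contains every $\eu(V)^{-1}f$ in it with $f(0)=0$. So $\cA^\emptyset/\cA^\emptyset_\bad$ is a quotient of $I(\xi)^{W_\xi}$. The same is true in section~\ref{sec:D5}, where $W_\xi=1$.

The Weyl group of $\fg^\chi$ sends $\lambda$ to $-\lambda$, so $\bar\xi\in W\xi^{-1}$. By complex conjugation, the multiplicity of $\pi$ in $\cR(\xi)$ equals that of $\tilde\pi$ in $\cR(\xi^{-1})$. For a constituent $\pi$ of $J(\xi)$, Lemma~\ref{dual} bounds this by the multiplicity of $\pi$ in $J(\xi)^{W_\xi}$.

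(b) Replacing $\xi$ by $w_\ell\xi^{-1}$ replaces each $J_v(\xi)$ by its contragredient. It preserves the properties of being distinguished and of being obstructed. So we may assume instead that $\tilde\pi\subset\cR(\xi^{-1})$ and that $\pi_v$ occurs in $J_v(\xi)$ for archimedean $v$. The spherical constituent of $I_v(\xi)$ lies in $J_v(\xi)$. Hence Lemma~\ref{dual} applies to every sufficiently large finite set $S$ of finite places. By (\ref{reduction}) and (\ref{surj}), $\cZ\ne\cZ_\bad$. Proposition~\ref{key} and section~\ref{sec:obstructed} show that $\xi$ is distinguished and not obstructed.

Finally let $v\in S$. The module $\cZ$ splits according to the components of $\cB_v$. By Proposition~\ref{key}, only components containing a Borel subalgebra through $e$ survive in $\cZ/\cZ_\bad$. The component of $\fb_{-C_w}$ corresponds to the exponent $w\xi_v$ of the Jacquet module. Since $H_v$ fixes $\lambda=h/2$, Lemma~\ref{sl2} gives $(w\lambda,\omega)\le0$ for all dominant $\omega$ whenever this component survives. Aubert duality twists the exponents by $w_\ell$ \cite{Aubert}. So the dual of $\pi_v$ satisfies Casselman's criterion for temperedness, and so does its contragredient. \qed

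\end{document}
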